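\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\opd}{\mathrm{opD}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\PGL}{\mathrm{PGL}_2}
\newcommand{\rv}{\mathrm{rv}}
\newcommand{\RV}{\mathrm{RV}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[Fields of finite op-dimension]{On Shelah's Conjecture, Henselianity, and Tame Topology for Fields of Finite op-Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
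We prove Shelah's conjecture on NIP fields for all unstable fields of finite op-dimension. Such a field is algebraically closed, is real closed, or has a non-trivial definable henselian valuation, and every definable valuation on it is henselian. The argument also gives a short proof of Johnson's theorem on unstable fields of finite dp-rank. We further show that such a field has a definable field topology in which the sets of full op-dimension are exactly the sets with interior. Cell decomposition for ordered fields of op-dimension one follows.
\end{abstract}

\maketitle

\section*{Introduction}

A model-theoretic dimension is traditionally tested by asking which fields it allows. For Morley rank, the answer is Macintyre's theorem. For dependent/NIP theories, the expected answer, which goes back to Shelah \cite{Sh863}, is that an infinite NIP field is separably closed, is real closed, or has a non-trivial henselian valuation. A companion conjecture says that every definable valuation on an NIP field is henselian. Johnson proved both conjectures for fields of finite dp-rank in a series of six papers (see \cite{J1,J2,J5,J6}).

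Finite dp-rank restricts two things at once: the number of independent orders on a set, and the complexity of its stable part. Guingona and Hill \cite{GH} introduced op-dimension, $\opd$, in order to measure only the first. They showed that it is sub-additive, is bounded by dp-rank, vanishes exactly on stable types, and agrees with o-minimal dimension. Simon \cite{SimonLO} later showed that it counts independent $\bigvee$-definable linear orders. Finite op-dimension is much weaker than finite dp-rank, even for unstable pure fields. For example, $\mathbb{C}((\Gamma))$ has finite op-dimension for every dense subgroup $\Gamma$ of $\RR$, although it need not be strongly dependent (Example \ref{ex:hahn}).

In this article, we show that a bound on the number of orders is all that the two conjectures require in the unstable case. Let $K$ be a field, possibly with extra structure, such that $0<\opd(K)<\omega$. We prove the following:
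\begin{itemize}
\item $K$ is algebraically closed, is real closed, or has a non-trivial henselian valuation definable in the language of rings (Theorem \ref{thm:main}).
\item Every definable valuation on $K$ is henselian, and any two are comparable (Theorem \ref{thm:hens}).
\item $K$ has a definable field topology in which a definable subset of $K$ has full op-dimension if and only if it has non-empty interior (Theorem \ref{thm:interior}).
\item If $K$ is ordered and $\opd(K)=1$, then $K$ has cell decomposition, and op-dimension is the topological dimension (Corollary \ref{cor:cells}). This answers, for fields, the question on cell decomposition asked in Section 3.1 of \cite{GH}.
\end{itemize}
It follows that every field of finite op-dimension is henselian over a residue field that is finite, real closed, or stable. We prove nothing new about stable fields. Indeed, what remains of Shelah's conjecture in finite op-dimension is exactly the stable fields conjecture (Corollary \ref{cor:stable}).

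We use none of Johnson's theorems, but the plan of the proof is his. The infinitesimals and the idea of Lemma \ref{lem:displace} come from \cite{J1}, their multiplicative counterpart from \cite{J2}, rings of finite weight from \cite{J5}, and the use of squaring from \cite{J6}. Proposition \ref{prop:inverse} is close to results of \cite{J7}. For the passage from topologies to henselian valuations, see also \cite{HHJ}.

Johnson's construction rests on the elimination of $\exists^\infty$ and on rank bounds for lattices of subgroups. Finite op-dimension does not supply these, since it places no restriction on stable quotients. We replace them in three ways. First, we measure largeness relative to a single $\PGL$-invariant family of sets, which makes it type-definable for free. Second, we obtain a bounded neighborhood from patterns that survive small perturbations. Third, a short density argument takes the place of the decomposition theory of \cite{J6}.

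\subsection{Outline of the Article}

In Section 1, we recall what we need about IRD-patterns and construct a group of infinitesimal M\"obius transformations. In Section 2, we study the resulting topology, prove the theorems on henselianity, and give examples. In Section 3, we compare op-dimension with the topology and treat ordered fields.

\subsection{Notation}

Fields may carry extra structure, and ``definable'' allows parameters. We work in a monster model, and type-definable sets are defined over small sets. A \emph{definable family} is the set of instances of one formula. We identify $\ell<\omega$ with $\{0,\dots,\ell-1\}$. For NIP theories we refer to \cite{Guide}, and for valuations to \cite{EP}.

\section{Definitions and Basic Results}

\subsection{IRD-Patterns and Indiscernible Rows}

We take as our definition the characterization of op-dimension in Section 1.3 of \cite{GH}.

\begin{defn}
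An \emph{IRD-pattern of depth $k$ and length $\ell$} in a set $X$ consists of sets $S_{ij}$ ($i<k$, $j<\ell$) such that, for every $f:k\to\ell$, some $a\in X$ satisfies
\[ a\in S_{ij}\iff j\geq f(i)\qquad(i<k,\ j<\ell). \]
For type-definable $X$, we say that $\opd(X)\geq k$ if a single definable family supplies IRD-patterns in $X$ of depth $k$ and every finite length. We write $\opd(a/A)$ for the op-dimension of $\tp(a/A)$.
\end{defn}

The following properties are immediate. Definable surjections do not raise op-dimension, and $\opd(X\times Y)\geq\opd(X)+\opd(Y)$. A one-sorted structure has op-dimension $0$ if and only if it is stable. If it has finite op-dimension, then it is NIP.

By a \emph{row} we mean a sequence $(b_q:q\in\QQ\setminus\{0\})$. Its \emph{halves} are the parts with $q<0$ and with $q>0$. A tuple $c$ \emph{cuts} the row by $\theta(x,y)$ if $\theta(c,b_q)$ holds exactly when $q>0$. The next fact is a standard use of Ramsey's Theorem and compactness.

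\begin{fact}\label{fact:rows}
Let $\theta_0,\dots,\theta_{k-1}$ be formulas over $A$.
\begin{enumerate}
\item Suppose $c$ cuts $k$ rows by these formulas, and the rows are mutually indiscernible over $A$. Then the formulas give IRD-patterns of depth $k$ and every length in $\tp(c/A)$.
\item Conversely, suppose they give such patterns in a set $X$ type-definable over $A$. Then there are $c\in X$ and rows as in (1) whose $2k$ halves are mutually indiscernible over $Ac$.
\end{enumerate}
\end{fact}

The following lemma is the argument behind sub-additivity in \cite{KOU,GH,SimonLO}, in the form that we need.

\begin{lemma}\label{lem:rows}
Suppose finitely many rows are mutually indiscernible over $A$, and their halves are mutually indiscernible over $Ad$. After deleting at most $\opd(d/A)$ rows, the remaining ones are mutually indiscernible over $Ad$.
\end{lemma}

\begin{proof}
Select finitely many terms from each row, in increasing order. The type of the selection over $Ad$ depends only on the number of terms taken from each half. Call a row \emph{visible} if, for some selection, this type changes when one term of that row is moved across $0$ without changing the order. The invisible rows are mutually indiscernible over $Ad$, since any two selections of the same shape from them are connected by such moves.

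For each visible row, fix a formula $\psi(z;y,w)$ over $A$ that witnesses the change at $z=d$, where $y$ is the moving term and $w$ lists the other selected terms. We may take all terms of $w$ to have indices outside $(-1,1)$. Restricted to $(-1,1)$, the visible rows are mutually indiscernible over $A$ together with all the tuples $w$, and $d$ cuts each of them by the corresponding $\psi$ or $\neg\psi$. So there are at most $\opd(d/A)$ visible rows.
\end{proof}

In particular, $\opd(ab/A)\leq\opd(a/A)+\opd(b/Aa)$. Hence, finite-to-one definable maps preserve op-dimension. Also, any field interpretable in a structure of finite op-dimension has finite op-dimension in its induced structure.

\begin{rem}\label{rem:shelah}
Naming externally definable sets in an NIP structure does not raise its op-dimension. By Shelah's theorem \cite{Sh783}, every set definable in the expansion is externally definable. Thus, a definable family of the expansion is the trace of a definable family of an elementary extension.
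\end{rem}

\subsection{Large Sets}

\emph{From now on, unless we say otherwise, $K$ is a monster model of a theory of fields with $\opd(K)=n$, where $0<n<\omega$. The letter $M$ denotes a small $\aleph_0$-saturated elementary submodel.}

A definable subset of $K$ is \emph{heavy} if it has op-dimension $n$. A type-definable set is \emph{heavy} if all of its definable supersets are. Heaviness involves a quantifier over formulas, which we remove as follows.

\begin{defn}
An \emph{invariant family} is a family $\cS$ of subsets of $\PP^1(K)$ that is definable without parameters and closed under the action of $\PGL(K)$. An arbitrary set $X\subseteq\PP^1(K)$ is \emph{$\cS$-large} if $\cS$ supplies IRD-patterns in $X$ of depth $n$ and every finite length.
\end{defn}

Any finitely many definable families are contained in one invariant family. So any finitely many heavy definable sets are $\cS$-large for a common $\cS$. We will freely use the following:
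\begin{itemize}
\item Being $\cS$-large is preserved by automorphisms and by $\PGL(K)$.
\item In a definable family $(X_b)$, the set of $b$ such that $X_b$ is $\cS$-large is type-definable.
\item Finite sets are not $\cS$-large. If $X\cup Y$ is $\cS$-large, then $X$ or $Y$ is, by the product Ramsey theorem.
\item If $X$ is $M$-definable and $\cS$-large, then $X(M)$ is $\cS$-large.
\end{itemize}

\begin{rem}\label{rem:cells}
If $X$ is definable and $\cS$-large, then it has patterns of every finite length in which all the \emph{cells} $\{a\in X:a\in S_{ij}\iff j\geq f(i)\}$ are $\cS$-large. To see this, use compactness to get a pattern indexed by $j\in\QQ$, and keep only the sets with $j\in\{0,\dots,\ell-1\}$.
\end{rem}

Below, $G$ is either the additive or the multiplicative group of $K$. We write it multiplicatively and regard it as the group of translations, or of dilations, in $\PGL(K)$.

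\begin{lemma}\label{lem:fiber}
Let $X,Y\subseteq G$ be $A$-definable and $\cS$-large. There is $\delta\in G$ such that $\opd(\delta/A)=n$ and $X\cap\delta^{-1}Y$ is $\cS$-large. If $A$ is a finite subset of $M$, then we may take $\delta\in M$.
\end{lemma}

\begin{proof}
Apply Fact \ref{fact:rows} to $X\times Y$. We get $a\in X$, $a'\in Y$, and $2n$ rows of members of $\cS$, of which $a$ cuts the first $n$ and $a'$ cuts the others. The rows are mutually indiscernible over $A$, and their halves are mutually indiscernible over $Aaa'$.

Let $\delta=a'a^{-1}$. By Lemma \ref{lem:rows}, at least $2n-\opd(\delta/A)\geq n$ of the rows are mutually indiscernible over $A\delta$. We have $a'\in S$ if and only if $a\in\delta^{-1}S$, and $\delta^{-1}S\in\cS$ whenever $S\in\cS$. So these rows give patterns from $\cS$ in $\tp(a/A\delta)$, and therefore in $X\cap\delta^{-1}Y$. Their depth is at most $n$, which forces $\opd(\delta/A)=n$. Both conclusions depend only on $\tp(\delta/A)$.
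\end{proof}

\subsection{Infinitesimal M\"obius Transformations}

\begin{defn}
Let $H_\cS$ be the set of $g\in\PGL(K)$ such that $Y\cap g^{-1}Y$ is $\cS$-large for every $M$-definable $\cS$-large set $Y$. Let $H=\bigcap_\cS H_\cS$, where $\cS$ ranges over the invariant families.
\end{defn}

\begin{lemma}\label{lem:displace}
Let $g\in H_\cS$, and let $X$ be $M$-definable and $\cS$-large. There is an $M$-definable $\cS$-large $Y\subseteq X$ such that $Y\setminus g^{-1}X$ is not $\cS$-large.
\end{lemma}

\begin{proof}
Suppose not. Then $g^{-1}X$ splits every $M$-definable $\cS$-large $Y\subseteq X$ into two $\cS$-large parts, because $Y\cap g^{-1}X\supseteq Y\cap g^{-1}Y$.

Let $Y_1,\dots,Y_m\subseteq X$ be $\cS$-large and definable over arbitrary parameters. Some automorphism $\sigma$ fixes the parameters of $X$ and carries those of the $Y_i$ into $M$. For $h=\sigma^{-1}(g)$, the set $h^{-1}X$ splits every $Y_i$ into two $\cS$-large parts. Starting from $X$ and iterating, we obtain $h_1,h_2,\dots$ such that all Boolean combinations of the sets $h_i^{-1}X$ are non-empty. This contradicts NIP.
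\end{proof}

\begin{prop}\label{prop:group}
Each $H_\cS$, and hence $H$, is a subgroup of $\PGL(K)$ that is type-definable over $M$ and normalized by $\PGL(M)$.
\end{prop}

\begin{proof}
Only closure under products needs an argument. Let $g,h\in H_\cS$, and let $X$ be $M$-definable and $\cS$-large. Take $Y$ from Lemma \ref{lem:displace} for $g$. Then
\[ X\cap(gh)^{-1}X\supseteq(Y\cap h^{-1}Y)\setminus h^{-1}(Y\setminus g^{-1}X). \]
The right side is an $\cS$-large set minus a set that is not $\cS$-large, so it is $\cS$-large.
\end{proof}

\begin{prop}\label{prop:smallest}
The group $G\cap H$ is the smallest heavy subgroup of $G$ that is type-definable over $M$. It is the intersection of the sets $XX^{-1}$, for $X\subseteq G$ heavy and $M$-definable, and these sets form a directed family.
\end{prop}

\begin{proof}
For $Y\subseteq G$ that is $M$-definable and $\cS$-large, let $N(Y)$ be the type-definable set of $\gamma\in G$ such that $Y\cap\gamma^{-1}Y$ is $\cS$-large. It is heavy by Lemma \ref{lem:fiber}. Given two such sets $Y_1,Y_2$, that lemma provides $\delta\in M$ such that $Y=Y_1\cap\delta^{-1}Y_2$ is $\cS$-large. Since $G$ is abelian,
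\[ N(Y)\subseteq N(Y_1)\cap N(Y_2)\quad\text{and}\quad YY^{-1}\subseteq Y_1Y_1^{-1}\cap Y_2Y_2^{-1}. \]
By compactness, $G\cap H_\cS=\bigcap_Y N(Y)$ is heavy. Likewise, the sets $XX^{-1}$ in the statement are directed, so their intersection $G_0$ is heavy. Clearly $G\cap H\subseteq G_0$.

Let $G_1\leq G$ be heavy and type-definable over $M$. Each $M$-definable $D\supseteq G_1$ contains $XX^{-1}$ for some $M$-definable $X\supseteq G_1$, and this $X$ is heavy. So $G_0\subseteq G_1$. Taking $G_1=G\cap H_\cS$ for every $\cS$, we get $G_0=G\cap H$.
\end{proof}

Write $J=J_M$ for this group when $G=(K,+)$, and $U$ for it when $G=K^\times$.

\begin{lemma}\label{lem:ring}
We have $U\subseteq1+J$, $J\cdot J\subseteq J$, and $J\cap M=\{0\}$. Also, $cJ=J$ for all $c\in M^\times$.
\end{lemma}

\begin{proof}
Conjugating translations by dilations gives $cJ=J$ for $c\in M^\times\cup U$. For $u\in U$, both $x\mapsto ux$ and its conjugate $x\mapsto u(x-1)+1$ lie in $H$, so $1-u\in J$. Every $M$-definable $X\supseteq U$ is heavy and so satisfies $J\subseteq X-X$. By compactness, $J\subseteq U-U$, and therefore $J\cdot J\subseteq J$.

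By Remark \ref{rem:cells}, there are disjoint heavy $M$-definable sets $Y_1,Y_2$. Choose $\delta\in M$ such that $Y=Y_1\cap(Y_2-\delta)$ is heavy. Then $\delta\notin Y-Y$, so $\delta\notin J$. Since $J$ is invariant under $M^\times$, it contains no non-zero element of $M$.
\end{proof}

\section{Henselianity}

\subsection{The Canonical Topology}

\begin{defn}
A \emph{neighborhood} is a definable set containing $X-X$ for some heavy definable $X\subseteq K$.
\end{defn}

An $M$-definable set is a neighborhood if and only if it contains $J_M$. One direction is compactness, and for the other we conjugate $X$ into $M$. Since $M$ is arbitrary, the results of Section 1 give the following:
\begin{itemize}
\item Neighborhoods are heavy and closed under finite intersections and under multiplication by elements of $K^\times$. Their intersection is $\{0\}$.
\item Every neighborhood $D$ contains a symmetric neighborhood $D'$ with $D'+D'\subseteq D$ and $D'D'\subseteq D$.
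\end{itemize}
So they are a base at $0$ for a Hausdorff, non-discrete ring topology, which we call the \emph{canonical topology}. A set $C$ is \emph{bounded} if every neighborhood contains $cC$ for some $c\neq0$. As in any ring topology on a field, finite sets are bounded, and so are finite unions, sums, and products of bounded sets.

\begin{prop}\label{prop:bounded}
There is a bounded neighborhood.
\end{prop}

\begin{proof}
Call a neighborhood $N$ \emph{$k$-robust} if there is a definable family with the following property. For every $\ell$, there are members $S_{ij}$ of the family ($i<k$, $j<\ell$), points $x_f$ ($f:k\to\ell$), and $c\neq0$ such that
\[ x_f+y\in S_{ij}\iff j\geq f(i)\qquad\text{for all }y\in cN. \]
Every neighborhood is $0$-robust, and none is $(n+1)$-robust. Let $N$ be $k$-robust with $k$ as large as possible. Choose a neighborhood $N_1$ with $N_1+N_1\subseteq N$. We claim that $N_1$ is bounded.

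If not, there is a neighborhood $D$ such that $cN_1\not\subseteq tD$ for all $c,t\neq0$. Write $E_r$ for the sum of $r$ copies of a set $E$. Choose a symmetric neighborhood $E\subseteq N_1$ with $E_5\subseteq D$ and $E\cdot E_5\subseteq D$. Choose a neighborhood $N'$ with $N'N'\subseteq E$. We show that $N'$ is $(k+1)$-robust, which is a contradiction.

Given $\ell$, take $S_{ij}$, $x_f$, and $c$ for $N$. Put $y_0=0$, and proceed recursively for $j<\ell$. First choose $t_j\neq0$ so that $t_jE$ contains all the $x_f$, the points $y_0,\dots,y_j$, and $t_0,\dots,t_{j-1}$. Then choose $y_{j+1}\in cN_1\setminus t_jD$. Finally, take a non-zero $c'\in cN'\cap\bigcap_{j<\ell}t_jN'$.

Let $z\in c'N'$ and $m<\ell$. Then $z$ lies in $cE$ and in every $t_jE$. Since $y_m+z\in cN$, the point $x_f+y_m+z$ belongs to the same sets $S_{ij}$ as $x_f$. If $j\geq m$, it belongs to $t_jE_3$. If it belonged to $t_jE_3$ for some $j<m$, we would have $y_m\in t_jE_5\subseteq t_{m-1}D$, contrary to the choice of $y_m$. So the sets $t_jE_3$ extend the pattern to depth $k+1$, with points $x_f+y_m$.
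\end{proof}

Fix a symmetric bounded neighborhood $B$ containing $1$. The sets $cB$ form a base, so the canonical topology is definable. From now on, $B$ is defined over $M$. By elementarity,
\[ J=J_M=\bigcap_{c\in M^\times}cB\qquad\text{is an ideal of the ring}\qquad R=R_M=\bigcup_{c\in M^\times}cB. \]
This ideal is non-zero and proper, and $M\subseteq R$.

\begin{prop}\label{prop:inverse}
The set $1+J$ is a subgroup of $R^\times$. Hence, the canonical topology is a field topology.
\end{prop}

\begin{proof}
It suffices to show that $u^{-1}\in R$ for every $u\in1+J$, since then $u^{-1}=1+(1-u)u^{-1}\in1+J$. Suppose this fails. Then, for all $c,c'\neq0$, there is a non-zero $u\in1+cB$ with $u^{-1}\notin c'B$. This holds in $M$, and therefore in $K$. By compactness, there are small models $M=M_0\preceq M_1\preceq\cdots$ and elements $u_i\in M_{i+1}$ with $u_i\in1+J_{M_i}$ and $u_i^{-1}\notin R_{M_i}$.

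For finite $S\subseteq\omega$, let $x_S=\prod_{j\in S}u_j$. If $i\in S$, then $x_S/u_i\in1+J\subseteq1+B$. If $i\notin S$, then $x_S=mw$ with $m\in M_i^\times$ and $w\in1+J_{M_{i+1}}$. In this case $x_S/u_i\in m/u_i+J_{M_{i+1}}$, so $x_S/u_i$ lies outside $R_{M_i}\supseteq1+B$. Thus, the formula $x/y\in1+B$ has the independence property, a contradiction.
\end{proof}

\subsection{The Ring of Bounded Elements}

\begin{prop}\label{prop:weight}
Among any $n+1$ elements of $K$, one is in the $R$-span of the others.
\end{prop}

\begin{proof}
Suppose $x_0,\dots,x_n$ is a counterexample. By Proposition \ref{prop:inverse} and compactness, there is $t\in M^\times$ with $1+tB\subseteq R^\times$. The set $N=\{\rho\in B:\rho B\subseteq tB\}$ is an $M$-definable neighborhood. Given $\ell$, choose $s_0,\dots,s_{\ell-1}\in M^\times$ with $s_j/s_m\in N$ whenever $j<m$. Choose $c\in M^\times$ such that every $s_j$ lies in $cB$. For $f:n+1\to\ell$, put
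\[ y_f=\sum_{i\leq n}s_{f(i)}x_i,\qquad S_{ij}=s_jx_iB+\sum_{i'\neq i}cx_{i'}B. \]
If $j\geq f(i)$, then $y_f\in S_{ij}$. If $j<f(i)$ and $y_f\in S_{ij}$, then $(s_{f(i)}-s_jb)x_i\in\sum_{i'\neq i}Rx_{i'}$ for some $b\in B$. But $s_{f(i)}-s_jb\in s_{f(i)}(1+tB)$ is a unit of $R$, so this is impossible. We have found patterns of depth $n+1$, a contradiction.
\end{proof}

\begin{prop}\label{prop:val}
The ring $R/J$ has Krull dimension $0$. Moreover, $K$ has a non-trivial externally definable valuation ring.
\end{prop}

\begin{proof}
Recall the weak approximation theorem \cite[Section 3.2]{EP}. If $V_1,\dots,V_k$ are pairwise incomparable valuation rings of $K$, then $\bigcap_iV_i$ has exactly $k$ maximal ideals $\fm_1,\dots,\fm_k$, and its localization at $\fm_i$ is $V_i$. Suppose every $V_i$ contains $R$. Choosing $x_i\in\bigcap_{j\neq i}\fm_j\setminus\fm_i$, we see from Proposition \ref{prop:weight} that $k\leq n$.

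So there are only finitely many minimal valuation rings above $R$, say $V_1,\dots,V_k$. Their intersection is the integral closure $\tilde R$ of $R$ in $K$. They are non-trivial, because $R$ is not a field. Note that $\tilde R$ is a small union of definable sets.

Suppose some non-maximal prime of $R$ contains $J$. By lying over, some non-maximal prime $\mathfrak q$ of $\tilde R$ contains $J$, say $\mathfrak q\subsetneq\fm_1$. By prime avoidance, choose $y\in\fm_1$ outside $\mathfrak q\cup\fm_2\cup\dots\cup\fm_k$. Then $\mathfrak q\subseteq yV_1$, because $V_1$ is a valuation ring and $y\notin\mathfrak qV_1$. Also, $y$ is a unit of every other $V_i$. Hence $J\subseteq y\tilde R$. By compactness, $cB\subseteq y\tilde R$ for some $c\in M^\times$. As $c\in cB$ is a unit, so is $y$, a contradiction.

For the second claim, fix $a\in\fm_1$ lying in no other $\fm_i$. Then
\[ V_1=\{x: xy\in\tilde R\text{ for some }y\in\tilde R\text{ with }1\in y\tilde R+a\tilde R\}. \]
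So $V_1$ is a small union of definable sets, and its maximal ideal $\fm$ is type-definable. Choose a definable $D$ with $\fm\subseteq D\subseteq V_1$, and a small model $M'$ containing a non-zero element of $\fm$. The set
\[ V=\bigcup_{c\in M'\setminus\{0\}}cV_1=\bigcup_{c\in M'\setminus\{0\}}cD \]
is a valuation ring, and the second union is directed. By saturation, $V\neq K$. Finally, a directed union of members of one definable family is externally definable, by compactness.
\end{proof}

\begin{prop}\label{prop:local}
The ring $R/J$ is local.
\end{prop}

\begin{proof}
A ring of Krull dimension $0$ with no non-trivial idempotents is local. So let $e\in R$ satisfy $e^2-e\in J$. We show that $e\in J$ or $e\in1+J$.

In characteristic $2$, the image of $J$ under the finite-to-one additive map $x\mapsto x^2-x$ is a heavy group, type-definable over $M$. By Proposition \ref{prop:smallest}, it contains $J$. So $e^2-e=\varepsilon^2-\varepsilon$ for some $\varepsilon\in J$, and $e\in\{\varepsilon,\varepsilon+1\}$.

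Now suppose the characteristic is not $2$. The same argument shows that every element of $U$ is the square of an element of $U$. For $\varepsilon\in J$, the matrices $\left(\begin{smallmatrix}1&\varepsilon\\0&1\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}1&0\\ \varepsilon&1\end{smallmatrix}\right)$, and $\left(\begin{smallmatrix}1-\varepsilon&\varepsilon\\-\varepsilon&1+\varepsilon\end{smallmatrix}\right)$ are conjugate under $\PGL(M)$, so all three lie in $H$. Put $w=1+\varepsilon$ and $\alpha=\varepsilon/w$. Then $\alpha\in J$ by Proposition \ref{prop:inverse}, and
\[
\begin{pmatrix}1-\varepsilon&\varepsilon\\-\varepsilon&1+\varepsilon\end{pmatrix}
=\begin{pmatrix}1&\alpha\\0&1\end{pmatrix}
\begin{pmatrix}w^{-1}&0\\0&w\end{pmatrix}
\begin{pmatrix}1&0\\-\alpha&1\end{pmatrix}.
\]
So the middle factor lies in $H$, which means that $w^2\in U$. Hence $w=\pm u$ for some $u\in U\subseteq1+J$, and the sign is $+$ because $2\notin J$. This proves that $1+J=U$.

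Since $(1-2e)^2\in1+J=U$, it follows that $1-2e=\pm u$ for some $u\in U$. Therefore, $e\in J$ or $e\in1+J$.
\end{proof}

\subsection{Definable Valuations and Shelah's Conjecture}

\begin{lemma}\label{lem:dense}
Let $\cO$ be a definable subring of $K$ with fraction field $K$. There is $c\neq0$ such that $c\cO\subseteq B+t\cO$ for all $t\neq0$.
\end{lemma}

\begin{proof}
Suppose not. By scaling, for every bounded set $C$ and every $s\neq0$, there are $x\in s\cO$ and $t\neq0$ with $x\notin C+t\cO$. We choose $a_i,x_i,t_i$ recursively. Take $a_i\neq0$ so that $a_iB$ contains all sums of subsets of $\{x_j:j<i\}$. The set $\bigcap_{j<i}t_j\cO$ contains $s\cO$ for some $s\neq0$. So we can choose $x_i\in\bigcap_{j<i}t_j\cO$ and $t_i\neq0$ with
\[ x_i\notin a_i(B-B)+t_i\cO. \]
For finite $S\subseteq\omega$, the sum $\sum_{j\in S}x_j$ now lies in $a_iB+t_i\cO$ if and only if $i\notin S$. This contradicts NIP.
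\end{proof}

\begin{prop}\label{prop:indep}
The field $K$ does not have two independent, non-trivial, definable valuation rings.
\end{prop}

\begin{proof}
Suppose $\cO_1,\cO_2$ are such rings. We may assume that they are defined over $M$. Every non-zero element of $K$ or its inverse lies in $\cO_i$, so $\cO_i$ is heavy. Being an additive group, it is a neighborhood. Hence $R\subseteq\bigcup_{c\in M^\times}c\cO_i$. It follows that $\mathfrak n_i=\bigcap_{c\in M^\times}c\cO_i$ is an $R$-module that contains $J$ but not $1$.

Let $\cO=\cO_1\cap\cO_2$, and fix a non-zero $t\in J$. By elementarity, the element $c$ of Lemma \ref{lem:dense} may be taken in $M$, so $\cO\subseteq R+t\cO$. By the approximation theorem for independent valuations, there is $z$ with $z\in t\cO_1$ and $1-z\in t\cO_2$. Then $z\in\cO$, so there is $e\in R$ with $e-z\in t\cO$. Now $e\in\mathfrak n_1$ and $1-e\in\mathfrak n_2$. Thus, neither $e$ nor $1-e$ is a unit modulo $J$, contradicting Proposition \ref{prop:local}.
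\end{proof}

In the remaining results of this subsection, $K$ need not be saturated.

\begin{thm}\label{thm:hens}
Let $K$ be a field of finite op-dimension. Any two definable valuation rings of $K$ are comparable, and every definable valuation ring of $K$ is henselian.
\end{thm}

\begin{proof}
Suppose $\cO_1,\cO_2$ are definable and incomparable. Their join $\cO_1\cO_2$ is a definable valuation ring, and they induce independent non-trivial valuation rings on its residue field. That field is interpretable, so it has finite op-dimension. It is unstable, as it has a non-trivial definable valuation. This contradicts Proposition \ref{prop:indep}, applied to a monster model of its theory.

Suppose a definable valuation ring $\cO$ is not henselian. Then it has two distinct, hence incomparable, extensions to some finite Galois extension $L$ of $K$. The field $L$ is interpretable in $K$, and the integral closure of $\cO$ in $L$ is definable. The two extensions are localizations of this semilocal ring at maximal ideals, so they are definable with parameters. This contradicts the first claim, applied to $L$.
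\end{proof}

We now use two results on the definability of valuations. Neither involves any model-theoretic tameness.

\begin{fact}\label{fact:def}
Let $(K,v)$ be a henselian valued field.
\begin{enumerate}
\item (Jahnke--Koenigsmann \cite{JK1,JK2}) If $v$ is non-trivial and $K$ is neither separably closed nor real closed, then some non-trivial valuation ring of $K$ is definable with parameters in the language of rings.
\item (Jahnke \cite{Jahnke}) If the residue field of $v$ is not separably closed, then $v$ is definable in the expansion of the pure field $K$ by its externally definable sets.
\end{enumerate}
\end{fact}

\begin{thm}\label{thm:main}
Let $K$ be an unstable field of finite op-dimension. Then $K$ is algebraically closed, is real closed, or has a non-trivial henselian valuation that is definable with parameters in the language of rings.
\end{thm}

\begin{proof}
If $K$ were imperfect, there would be a definable injection $K^2\to K$. This is impossible because $0<\opd(K)<\omega$. So we may assume that $K$ is neither separably closed nor real closed.

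Let $K^*\succeq K$ be a monster model. By Proposition \ref{prop:val}, it has a non-trivial externally definable valuation ring $V$. By Remark \ref{rem:shelah}, $(K^*,V)$ has finite op-dimension, so $V$ is henselian by Theorem \ref{thm:hens}. By Fact \ref{fact:def}(1), the pure field $K^*$ defines a non-trivial valuation ring. By elementarity, so does $K$. This ring is henselian, again by Theorem \ref{thm:hens}.
\end{proof}

\begin{cor}\label{cor:stable}
Every field of finite op-dimension has a henselian valuation, possibly trivial, whose residue field is finite, real closed, or stable as a pure field. Shelah's conjecture holds for all fields of finite op-dimension if and only if every infinite stable field is separably closed.
\end{cor}

\begin{proof}
The residue field $k$ of the canonical henselian valuation is either separably closed or has no non-trivial henselian valuation \cite[Section 4.4]{EP}. In the first case, $k$ is stable. Otherwise, $k$ has finite op-dimension by Fact \ref{fact:def}(2) and Remark \ref{rem:shelah}, and we apply Theorem \ref{thm:main} to it.

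By Theorem \ref{thm:main}, the second claim concerns only stable fields. Such a field is not real closed. If it has a non-trivial henselian valuation, then it is separably closed by Fact \ref{fact:def}(1).
\end{proof}

\begin{rem}
Infinite stable fields of finite dp-rank are algebraically closed \cite{HP}, and op-dimension is at most dp-rank. So Theorems \ref{thm:hens} and \ref{thm:main} recover the two main theorems of \cite{J6}.
\end{rem}

\subsection{A Converse, and Examples}

\begin{prop}\label{prop:transfer}
Let $(K,v)$ be henselian, with residue field $k$ of characteristic $0$ and value group $\Gamma$. Then $\opd(K,v)\leq1+\opd(k)+\opd(\Gamma)$.
\end{prop}

\begin{proof}
Let $\rv:K\to\RV$ be the leading term map. The sorts $k$ and $\Gamma$ are pure and stably embedded, so $\opd(\RV)\leq\opd(k)+\opd(\Gamma)$ by sub-additivity. By \cite[Proposition 5.1]{Flenner}, for every definable $X\subseteq K$ there are finitely many \emph{centers} $c\in K$ such that membership of $x$ in $X$ depends only on the values $\rv(x-c)$.

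Suppose $a\in K$ cuts $m$ mutually indiscernible rows by formulas $\theta_i(x,y)$. Enlarging the parameters and extracting again, we may assume that each term $b$ of the $i$th row lists centers for $\theta_i(x,b)$. For one of the rows, the values $v(a-c)$ at its centers are cofinal among the values at all centers.

Select $\ell$ terms from each half of each of the other rows. Choose a center $c$ from the distinguished row with $v(a-c)\geq v(a-c')$ for all centers $c'$ in the selection. Then $\rv(x-c)=\rv(a-c)$ implies $\rv(x-c')=\rv(a-c')$ for all such $c'$. So, for each selected $b$, the formula
\[ \exists x\,\big(\rv(x-c)=z\wedge\theta_i(x,b)\big) \]
holds at $z=\rv(a-c)$ if and only if $\theta_i(a,b)$ holds. The other rows are mutually indiscernible over $c$, so these formulas give a pattern of depth $m-1$ and length $\ell$ in $\RV$. As $\ell$ is arbitrary, $m-1\leq\opd(\RV)$.
\end{proof}

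\begin{example}\label{ex:hahn}
Let $\Gamma$ be a dense subgroup of $\RR$. It eliminates quantifiers once congruences are named \cite{Weis}. So a row as in Fact \ref{fact:rows}(2) is cut by an atomic formula or the negation of one. Equations and congruences are stable, and two families of half-lines cannot form a pattern of depth $2$. Hence $\opd(\Gamma)=1$, and the fields $\mathbb C((\Gamma))$ and $\RR((\Gamma))$ have finite op-dimension.

Now let $\Gamma$ be free abelian of infinite rank. In either field, the group of $p$th powers has infinite index for every prime $p$. The cosets of these groups form an ICT-pattern of infinite depth. So these pure fields are not strongly dependent, and in particular they have infinite dp-rank.
\end{example}

\section{Connections to Tame Topology}

\subsection{op-Dimension and Interior}

We return to the monster model $K$ with $0<\opd(K)=n<\omega$, equipped with its canonical topology.

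\begin{lemma}\label{lem:finite}
Let $X\subseteq K$ be heavy and $M$-definable, and let $\varepsilon_1,\dots,\varepsilon_p\in J$. There is $a\in X(M)$ such that $a+\varepsilon_i\in X$ for all $i$.
\end{lemma}

\begin{proof}
Say $X$ is $\cS$-large. Applying Lemma \ref{lem:displace} $p$ times, we get an $M$-definable $\cS$-large $Y\subseteq X$ such that no $Y\setminus(X-\varepsilon_i)$ is $\cS$-large. These finitely many sets cannot cover the $\cS$-large set $Y(M)$.
\end{proof}

The next lemma smooths a definable set by taking a majority vote among its translates. For $S\subseteq K$ and $\bar\delta\in K^r$, let
\[ S^{\bar\delta}=\{x:x+\delta_i\in S\text{ for more than }r/2\text{ indices }i\}. \]
We use the Vapnik--Chervonenkis theorem (see \cite[Chapter 6]{Guide}) in the following form. For every NIP family there is $r$ such that every finitely supported probability measure is approximated on that family, with error less than $1/4$, by a list of $r$ points from its support. The idea of combining this with the minimax theorem is taken from \cite{MY}.

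\begin{lemma}\label{lem:smooth}
For every definable family $\mathcal T$ of subsets of $K$, there is $r$ with the following property. Given heavy definable sets $Y_1,\dots,Y_m$, there are $\bar\delta\in K^r$ and definable open sets $O_k$ meeting $Y_k$ such that, for all $S\in\mathcal T$ and $k\leq m$,
\[ Y_k\subseteq S\implies O_k\subseteq S^{\bar\delta},\qquad Y_k\cap S=\emptyset\implies O_k\cap S^{\bar\delta}=\emptyset. \]
\end{lemma}

\begin{proof}
Let $r$ be the Vapnik--Chervonenkis bound for the translates of members of $\mathcal T$. By repeated use of Lemma \ref{lem:fiber}, there are $y_k$ such that $\Delta=\bigcap_k(Y_k-y_k)$ is heavy. Translating, we may assume that $0\in\Delta$, so that $y_k\in Y_k$. Choose $M$ so that $\Delta$ is $M$-definable.

Let $p$ be the Vapnik--Chervonenkis bound for the translates of $\Delta$. By Lemma \ref{lem:finite} and compactness, there are a neighborhood $N$ and a finite $F\subseteq\Delta$ such that any $p$ elements of $N$ lie in a common set $\Delta-a$ with $a\in F$. So every finitely supported probability measure on $N$ gives measure at least $3/4$ to one of these sets. By the minimax theorem, there is a probability measure $\nu$ on $F$ such that
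\[ \nu\{a\in F:a+\varepsilon\in\Delta\}\geq3/4\qquad\text{for every }\varepsilon\in N. \]
Let $\bar\delta\in F^r$ approximate $\nu$ on the translates of members of $\mathcal T$. Let $O_k$ be the interior of $y_k+N$, which contains $y_k$.

If $x\in O_k$, then $\nu(Y_k-x)\geq3/4$. So $\nu(S-x)\geq3/4$ when $Y_k\subseteq S$, and $\nu(S-x)\leq1/4$ when $Y_k\cap S=\emptyset$. The lemma follows.
\end{proof}

\begin{thm}\label{thm:interior}
A definable set $X\subseteq K$ has op-dimension $n$ if and only if it has non-empty interior. The boundary of any definable subset of $K$ has op-dimension less than $n$.
\end{thm}

\begin{proof}
First, we show that a definable set $X$ that is dense in a non-empty definable open set $V$ is heavy. The set $V$ is heavy, say $\cS$-large. By Remark \ref{rem:cells}, it has a pattern $(S_{ij})$ of depth $n$ and any given length whose cells are heavy. Apply Lemma \ref{lem:smooth} to the cells. Each cell of the new pattern $(S_{ij}^{\bar\delta})$ contains a non-empty open subset of $V$, and so meets $X$. The sets $S_{ij}^{\bar\delta}$ come from a definable family that does not depend on the length. Hence, $X$ is heavy.

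Second, a definable set $X$ and its complement cannot both be dense in such a $V$. Suppose they are. Given non-empty definable open sets $V_1,\dots,V_m\subseteq V$, all the sets $V_k\cap X$ and $V_k\setminus X$ are heavy by the first step. Apply Lemma \ref{lem:smooth} to them, with $\mathcal T=\{X\}$. We get $\bar\delta$ such that every $V_k$ has one non-empty definable open subset inside $X^{\bar\delta}$ and another disjoint from it. Iterating shows that the family of sets $X^{\bar\delta}$ has the independence property, a contradiction. Thus, the boundary of every definable set has empty interior.

Sets with interior are heavy. Conversely, suppose $X$ is heavy and $M$-definable, with empty interior. By the second step, $X$ is nowhere dense. So, for every finite $F\subseteq K$, every neighborhood contains some $\varepsilon$ with $(F+\varepsilon)\cap X=\emptyset$. By compactness, there is $\varepsilon\in J$ with $(X(M)+\varepsilon)\cap X=\emptyset$. This contradicts Lemma \ref{lem:finite}. The claim about boundaries now follows from the second step.
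\end{proof}

In particular, having full op-dimension is a definable condition in families of subsets of $K$.

\subsection{Cell Decomposition in Ordered Fields}

A \emph{$d$-cell} is a definable subset of $K^m$ that some coordinate projection maps homeomorphically onto a non-empty open subset of $K^d$. We use the following case of a theorem of Dolich and Goodrick \cite{DG}. If $K$ is a saturated ordered field in which every infinite definable subset of $K$ has interior, then every definable subset of $K^m$ is a finite union of cells.

\begin{cor}\label{cor:cells}
Let $K$ be an expansion of an ordered field with $\opd(K)=1$.
\begin{enumerate}
\item Every definable subset of $K$ has finite boundary in the order topology.
\item Every non-empty definable $X\subseteq K^m$ is a finite union of cells, and $\opd(X)$ is the largest $d$ such that $X$ contains a $d$-cell.
\end{enumerate}
In particular, an expansion of $(\RR,+,\cdot,<)$ has op-dimension $1$ if and only if it is o-minimal.
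\end{cor}

\begin{proof}
We may work in a monster model. The order gives a pattern of depth $1$ in every infinite set, so the heavy definable sets are exactly the infinite ones. In particular, every open interval around $0$ is a neighborhood, and $R$ is contained in the convex hull of $M$.

By Proposition \ref{prop:weight}, $R$ is a valuation ring. So it contains every element that is infinitesimal over $M$ in the sense of the order. By compactness, some $cB$ contains an interval around $0$. Thus, the canonical topology is the order topology.

Theorem \ref{thm:interior} now gives (1). It also shows that infinite definable subsets of $K$ have interior, so cell decomposition follows from \cite{DG}. A $d$-cell is in definable bijection with a subset of $K^d$ that contains a box, so it has op-dimension $d$. This gives (2).

Finally, a subset of $\RR$ with finite boundary is a finite union of points and intervals. Conversely, o-minimal structures have op-dimension $1$ by \cite[Theorem 3.1]{GH}.
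\end{proof}

\begin{rem}
Multiplication is essential here. The structure $(\RR,+,<,\QQ)$ has op-dimension $1$, by quantifier elimination and the argument of Example \ref{ex:hahn}, yet it defines a dense and codense set. A cell decomposition for arbitrary dense orders of op-dimension $1$ would have to allow for such sets, and we do not obtain one.
\end{rem}

\end{document}
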